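\documentclass[11pt]{amsproc}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks,linkcolor=red,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\cn}[1]{\mathopen{|\!|\!|}#1\mathclose{|\!|\!|}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
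\newcommand{\U}{\mathrm{U}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\SU}{\mathrm{SU}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ad}{ad}

\title[Word maps on unitary groups]{Surjectivity of word maps for unitary groups of von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every non-trivial word in a free group defines a surjective word map on the unitary group of every factor of type II$_1$. More generally, all non-trivial word maps are surjective on the unitary group of a von Neumann algebra if and only if the algebra has no finite type I summand. They are also surjective on the identity component of the unitary group of the Calkin algebra. The proof in type II$_1$ combines paving over nilpotent groups with a Newton iteration in a scale of Banach subalgebras of the factor.
\end{abstract}

\maketitle

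\section{Introduction and preliminaries}

Let $\bF$ be the free group on $\bx_1,\dots,\bx_d$. For a word $w\in\bF$ and a group $G$ we write
$$w(G)\coloneqq\{w(a_1,\dots,a_d)\mid a_1,\dots,a_d\in G\},$$
and we say that $w$ is \textbf{surjective} on $G$ if $w(G)=G$. The set $w(G)$ is a union of conjugacy classes. Hence a bound on the number of conjugates of an element needed to cover $G$ also bounds the number of word values needed to do so. For finite simple groups this was a principal application of the work of Liebeck--Shalev \cite{LS}. Later, Larsen--Shalev--Tiep \cite{LST} showed that two values of a given word $w\neq 1$ suffice in all large non-abelian finite simple groups. That a single commutator suffices is Ore's conjecture, proved in \cite{LOST}.

Every element of $\SU(n)$ is a commutator \cite{Go}, but for fixed $n$ there are non-trivial words all of whose values are arbitrarily close to the identity \cite{Th}. Larsen asked whether a fixed non-trivial word becomes surjective in large rank, see \cite{ET}. Elkasapy--Thom \cite{ET} proved surjectivity on infinitely many $\SU(n)$ for two-letter words outside the second derived subgroup. For arbitrary $w\ne1$, Hui--Larsen--Shalev \cite{HLS} showed that $w(\SU(n))^2=\SU(n)$ for large $n$, and Schneider--Thom \cite{ST} showed that $w(\U(n))$ becomes dense in the normalized rank metric.

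Less is known for factors of type II$_1$. Broise \cite{Br} proved that their unitary groups are perfect. Dowerk--Thom established bounded normal generation, the analogue of the Liebeck--Shalev theorem, for projective unitary groups of II$_1$ factors \cite{DT1}, and went on to treat type III factors and the Calkin algebra \cite{DT2}. As a consequence, every element of these groups is a product of boundedly many values of $w^{\pm1}$. Very recently, Wang--Wang--Zhang \cite[Theorem 2.7]{WWZ} proved the analogue of Ore's conjecture: every unitary in a II$_1$ factor is a single commutator of unitaries.

Our main result says that a single value suffices for every word.

\begin{thm}\label{thm_II1}
Let $\cM$ be a factor of type $\mathrm{II}_1$ and let $w\in\bF$ be non-trivial. For every $g\in\U(\cM)$ there exist $a_1,\dots,a_d\in\U(\cM)$ such that
$$g=w(a_1,\dots,a_d).$$
\end{thm}

Infinite factors are much easier to handle, and we obtain a complete answer for von Neumann algebras. No separability is assumed.

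\begin{thm}\label{thm_general}
Let $\cM$ be a von Neumann algebra. Every non-trivial word is surjective on $\U(\cM)$ if and only if $\cM$ has no non-zero direct summand of finite type $\mathrm{I}$. In particular, every non-trivial word is surjective on $\U(\cM)$ and on $\PU(\cM)$ for each infinite-dimensional factor $\cM$.
\end{thm}

\begin{cor}\label{cor_calkin}
Let $\U_0(\cC)$ be the identity component of the unitary group of the Calkin algebra. Every non-trivial word is surjective on $\U_0(\cC)$, and hence on $\PU_0(\cC)$.
\end{cor}

The point of Theorem \ref{thm_II1} is that the equation is solved exactly, inside the given factor. It follows from \cite{ST} that $w(\U(\cM))$ is dense in the $2$-norm. However, unitaries with the same spectral measure need not be conjugate, and exact solutions cannot in general be found in hyperfinite subalgebras. For example, a canonical generator $g$ of a free group factor generates a maximal amenable subalgebra \cite{Po}. So if $w$ lies in the commutator subgroup, then every solution of $w(a)=g$ generates a non-amenable algebra.

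The proof goes as follows. By exhaustion it is enough to treat one non-zero spectral piece of $g$, and we choose a piece whose spectrum forms two tiny clusters near a scalar. We look for a solution among monomial matrices over a corner of $\cM$, indexed by a finite nilpotent quotient of $\bF$. The linearized equation is then governed by a Fox derivative of $w$. For scalar entries this is the method of Schneider--Thom \cite{ST}, which extends \cite{Go,ET}; it controls all but a small proportion of the diagonal entries. We reach the remaining ones by conjugating each block of the target separately. Even then the derivative need not have closed range, and we are forced to use a Newton iteration with shrinking weights, in the style of Kolmogorov and Moser \cite{Mo}.

Section \ref{sec_inf} deals with infinite factors. Section \ref{sec_nil} contains the combinatorial input for the proof of Theorem \ref{thm_II1}, which is given in Section \ref{sec_II1}. Theorem \ref{thm_general} is deduced in Section \ref{sec_general}.

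We denote the lower central series by $\bF=\gamma_1\bF\supseteq\gamma_2\bF\supseteq\cdots$. For operators, $[y,z]$ always means $yz-zy$. The following reductions will be used throughout.

\begin{lem}\label{lem_red}
Let $\cM$ be a von Neumann algebra and $w\in\bF$.
\begin{enumerate}
\item[(i)] If $w\notin\gamma_2\bF$, then $w$ is surjective on $\U(\cM)$. If $w$ is surjective on $\U(\cM)$, then so is $w^n$ for $n\neq0$.
\item[(ii)] Let $(p_j)$ be orthogonal projections with sum $1$ which commute with $g\in\U(\cM)$. If $gp_j\in w(\U(p_j\cM p_j))$ for all $j$, then $g\in w(\U(\cM))$.
\end{enumerate}
\end{lem}
\begin{proof}
Unitaries have roots of all orders by Borel functional calculus. If some letter has non-zero exponent sum in $w$, substitute $1$ for the other letters. This gives (i). For (ii), take the direct sum of the solutions.
\end{proof}

\section{Word maps for infinite factors}\label{sec_inf}

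The argument in this section is a direct application of a theorem of Cohen--Lyndon \cite{CL}, and may well be known to experts. Their theorem reads as follows. If $w\neq1$ is not a proper power and $N$ is its normal closure, then there is a set $\Theta$ of coset representatives for $N$ in $\bF$ such that the elements $\theta^{-1}w\theta$, $\theta\in\Theta$, form a free basis of $N$.

\begin{prop}\label{prop_inf}
Let $\cM$ be an infinite factor with separable predual. Then every non-trivial word is surjective on $\U(\cM)$.
\end{prop}
\begin{proof}
By Lemma \ref{lem_red} we may assume that $w\in\gamma_2\bF$ is not a proper power. Then $\Theta$ is countably infinite. Let $g\in\U(\cM)$. Kadison \cite{Ka} proved that a normal matrix over a von Neumann algebra is unitarily conjugate to a diagonal one. As $\cM\cong M_2(\cM)$, there is a projection $p_1$ commuting with $g$ such that $p_1\sim1-p_1\sim1$. Repeating this under $1-p_1$ and so on, we get orthogonal projections $p_1,p_2,\ldots$ which commute with $g$ and are equivalent to $1$. After enlarging $p_1$, their sum is $1$. So we can identify $\cM$ with $B(\ell^2\Theta)\mathbin{\bar\otimes}\cP$, where $\cP=p_1\cM p_1$, in such a way that $g=\sum_\theta e_{\theta\theta}\otimes g_\theta$.

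Define a homomorphism $\pi\colon N\to\U(\cP)$ by $\pi(\theta^{-1}w\theta)=g_\theta$. For $y\in\bF$ let $y\cdot\theta\in\Theta$ be the representative of $y\theta N$. The induced representation
$$\rho(y)\coloneqq\sum_{\theta\in\Theta}e_{y\cdot\theta,\theta}\otimes\pi\big((y\cdot\theta)^{-1}y\theta\big)$$
is a homomorphism $\bF\to\U(\cM)$ with $\rho(w)=g$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_calkin}]
The group $\U_0(\cC)$ is the image of $\U(\ell^2\bbN)$ under the quotient map, and surjectivity of a word passes to quotient groups. Now apply Proposition \ref{prop_inf} to $B(\ell^2\bbN)$.
\end{proof}

\section{Interpolation over nilpotent groups}\label{sec_nil}

In this section $Q$ is a finitely generated torsion-free nilpotent group, with word length $\abs{\cdot}$ and balls $B_r$, and $f$ is a non-zero element of the group ring $\bbR Q$. We use three classical facts: $Q$ has polynomial growth, $\bbR Q$ has no zero divisors, and $Q$ embeds in a group of upper unitriangular integer matrices.

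For a finite quotient $X$ of $Q$, let $\cA_X$ be the algebraic crossed product $\bbR^X\rtimes Q$. Its elements are the finite sums $b=\sum_{q\in Q}b_q\,q$ with $b_q\in\bbR^X$. It carries the submultiplicative norm $\norm{b}_{\ell^1}\coloneqq\sum_q\norm{b_q}_\infty$, and it acts on functions on $X$ by
$$(b\phi)(x)=\sum_q b_q(x)\,\phi(q^{-1}x).$$
We say that a finite quotient $X'$ \textbf{refines} $X$ if $Q\to X$ factors through $X'$. In that case we pull back subsets and functions from $X$ to $X'$, and $\cA_X\subseteq\cA_{X'}$ isometrically.

The first lemma is a standard F{\o}lner argument; compare \cite{El,ST}.

\begin{lem}\label{lem_folner}
There is a constant $C$ such that the following holds for all large $r$. If $X$ is a quotient of $Q$, finite or not, into which $B_{2r}$ injects, then the diagonal entries of the orthogonal projection $P_X$ of $\ell^2X$ onto $(f\ell^2X)^\perp$ are at most $C\log(r)/r$. In particular, $f^*$ is injective on $\ell^2Q$.
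\end{lem}
\begin{proof}
Let $f$ be supported in $B_l$ with $l\ge 1$. By polynomial growth and the pigeonhole principle, there is $r'\le 2r-l$ with $\abs{B_{r'}}\geq(1-C\log(r)/r)\abs{B_{r'+l}}$. The projection $P_X$ commutes with right translations, so its diagonal is a constant $\kappa$. It annihilates the subspace $f\ell^2B_{r'}$ of $\ell^2B_{r'+l}$, which has dimension $\abs{B_{r'}}$ since $f$ is not a zero divisor. Taking the trace of the compression of $P_X$ to $\ell^2B_{r'+l}$ gives $\kappa\abs{B_{r'+l}}\le\abs{B_{r'+l}}-\abs{B_{r'}}$. For the last claim, take $X=Q$ and let $r\to\infty$.
\end{proof}

\begin{lem}\label{lem_signs}
Let $X_0$ be a finite quotient of $Q$ and $\alpha>0$. There exist a finite quotient $X$ refining $X_0$ and a function $\omega\colon X\to\{\pm1\}$ such that for every $A\subseteq X_0$, the function $\omega1_A$ has distance at most $\alpha$ from $f\bbR^X$ in the supremum norm.
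\end{lem}
\begin{proof}
In a unitriangular representation, the matrix entries of the elements of $B_{2r}$ are bounded by a polynomial in $r$. Reduce modulo a suitable integer, and let $X$ be the image of $Q$ in the product of the resulting finite group with $X_0$. Then $B_{2r}$ injects into $X$, and $\abs X$ is bounded by a polynomial in $r$.

Choose the signs $\omega(x)$ independently and uniformly at random. The sum of the squares of the entries in a row of $P_X$ equals its diagonal entry. By Lemma \ref{lem_folner} and Hoeffding's inequality, the event $\abs{P_X(\omega1_A)(x)}>\alpha$ has probability at most $2\exp(-\alpha^2r/(2C\log r))$. There are $2^{\abs{X_0}}\abs X$ such events, so for large $r$ some $\omega$ avoids all of them. It remains to note that $(1-P_X)(\omega1_A)\in f\bbR^X$.
\end{proof}

Next we need the theorem of Marcus--Spielman--Srivastava \cite[Corollary 1.5]{MSS}. If finitely many vectors $v_x$ in a finite-dimensional Hilbert space satisfy $\sum_xv_xv_x^*=1$ and $\norm{v_x}^2\le\alpha$, then for each $n$ the index set has a partition $S_1,\dots,S_n$ with
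$$\Big\lVert\sum_{x\in S_j}v_xv_x^*\Big\rVert\le\big(n^{-1/2}+\alpha^{1/2}\big)^2\quad\text{for all }j.$$
By adding further short vectors one sees that $\sum_xv_xv_x^*\le1$ is sufficient. The passage from the operator norm to the $\ell^1$-norm in the next proof follows an idea of Hulanicki \cite{Hu}.

\begin{lem}\label{lem_paving}
There exist a finite quotient $X$ of $Q$, a partition $X=S_1\sqcup\dots\sqcup S_5$ and elements $K_1,\dots,K_5\in\cA_X$ such that, with $p_j\coloneqq1-1_{S_j}$,
\begin{equation}\label{eq_paving}
b_j\coloneqq p_j-p_jfK_j\quad\text{satisfies}\quad\norm{b_j}_{\ell^1}\le1/4\qquad(1\le j\le5).
\end{equation}
\end{lem}
\begin{proof}
Fix $\alpha>0$ with $4(5^{-1/2}+\alpha^{1/2})^2\le9/10$. By Lemma \ref{lem_folner}, the powers of $1-ff^*/\norm f_{\ell^1}^2$ tend strongly to zero on $\ell^2Q$. Let $h\in\bbR Q$ be a power whose coefficient at the identity is at most $\alpha$. Then $1-h=fh'$ for some $h'\in\bbR Q$. Let $h$ be supported in $B_l$. Choose $m\ge1$ with $\abs{B_{ml}}(9/10)^m\le1/4$, and then a finite quotient $X$ into which $B_{ml}$ injects.

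On $\ell^2X$, the operator $h$ is a positive contraction with diagonal entries at most $\alpha$. Apply the theorem above with $n=5$ to the columns of $h^{1/2}$. For the resulting partition, the operator norms on $\ell^2X$ satisfy
$$\norm{p_jhp_j}=\norm{h^{1/2}p_jh^{1/2}}\le\sum_{i\neq j}\norm{h^{1/2}1_{S_i}h^{1/2}}\le9/10.$$
Put $K_j\coloneqq h'p_j\sum_{n=0}^{m-1}(p_jhp_j)^n$. Then $b_j=(p_jhp_j)^m$. This element is supported in $B_{ml}$, so each value $(b_j)_q(x)$ with $q\in B_{ml}$ is a matrix entry of the operator $b_j$ on $\ell^2X$. Hence $\norm{b_j}_{\ell^1}\le\abs{B_{ml}}(9/10)^m\le1/4$.
\end{proof}

Suppose that $\cA_X$ acts by bounded operators on a Banach space of functions, and that $b_j$ acts with norm less than one. Since $p_jb_j=b_j$, the operator
\begin{equation}\label{eq_G}
G_j\coloneqq K_j(1-b_j)^{-1}\quad\text{satisfies}\quad p_jfG_j=p_j.
\end{equation}
In other words, $fG_jy$ agrees with $y$ outside $S_j$. So an element of the range of $f$ can be prescribed freely off any one of the five sets.

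\begin{prop}\label{prop_nil}
The data in Lemma \ref{lem_paving} can be chosen so that there exist $\phi_1,\phi_2\in f\bbR^X$ with
$$\phi_1^2+\phi_2^2=1,\qquad\phi_1|_{S_1}=0,\qquad\phi_2|_{S_2}=0.$$
\end{prop}
\begin{proof}
Let $X_0$, $S_j$, $K_j$ be given by Lemma \ref{lem_paving}. Condition \eqref{eq_paving} persists for every refinement $X$ of $X_0$. On $(\bbR^X,\norm{\cdot}_\infty)$, the operators $fG_j$ have norm at most $C\coloneqq1+2\norm f_{\ell^1}\max_j\norm{K_j}_{\ell^1}$, which does not depend on $X$. Put $r\coloneqq1/(2C)$ and $\alpha\coloneqq r/(2+2C)$, and take $X$ and $\omega$ from Lemma \ref{lem_signs}. Let
$$\psi_1\coloneqq\omega1_{S_2\cup S_4\cup S_5},\qquad\psi_2\coloneqq\omega1_{S_1\cup S_3},$$
and choose $\psi_j'\in f\bbR^X$ with $\norm{\psi_j-\psi'_j}_\infty\le\alpha$.

Consider the compact convex set of pairs $(\phi_1,\phi_2)$ with $\norm{\phi_j-\psi_j}_\infty\le r$. For such a pair put $\theta_1\coloneqq\psi_1\sqrt{1-\phi_2^2}$ and $\theta_2\coloneqq\psi_2\sqrt{1-\phi_1^2}$, where $\theta_j$ is understood to vanish wherever $\psi_j$ does. Then $\norm{\theta_j-\psi_j}_\infty\le r^2$. Since $\alpha+C(r^2+\alpha)=r$, the continuous map
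$$(\phi_1,\phi_2)\mapsto\big(\psi_1'+fG_3(\theta_1-\psi_1'),\ \psi_2'+fG_4(\theta_2-\psi_2')\big)$$
sends this set to itself. By Brouwer's theorem it has a fixed point, whose components lie in $f\bbR^X$. By \eqref{eq_G}, we have $\phi_1=\theta_1$ outside $S_3$ and $\phi_2=\theta_2$ outside $S_4$. The first equality gives $\phi_1=0$ on $S_1$ and $\phi_1^2+\phi_2^2=1$ on $S_2\cup S_4\cup S_5$. The second gives $\phi_2=0$ on $S_2$ and $\phi_1^2+\phi_2^2=1$ on $S_1\cup S_3$.
\end{proof}

\section{Word maps for type \texorpdfstring{II$_1$}{II1} factors}\label{sec_II1}

By Lemma \ref{lem_red}, and since $\bF$ is residually nilpotent, we may assume that $w\in\gamma_c\bF\setminus\gamma_{c+1}\bF$ with $c\ge2$. The group $Q\coloneqq\bF/\gamma_c\bF$ is torsion-free and nilpotent, and we give it the generators $\bx_j$. By \cite{Fo}, all Fox derivatives of a word vanish in $\bbZ Q$ only if the word lies in the commutator subgroup of $\gamma_c\bF$. That subgroup is contained in $\gamma_{c+1}\bF$. After renumbering the letters, we may therefore assume that the image $f\in\bbZ Q$ of $\partial w/\partial\bx_1$ is non-zero. We fix $X$, $S_j$, $K_j$, $b_j$, $\phi_1$, $\phi_2$ as in Proposition \ref{prop_nil}.

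We begin with scalar targets.

\begin{lem}\label{lem_scalar}
For every $\mathrm{II}_1$ factor $\cP$ and every $\lambda\in S^1$, there is a homomorphism $\pi\colon\bF\to\U(\cP)$ with $\pi(\gamma_c\bF)\subseteq S^1$ and $\pi(w)=\lambda$.
\end{lem}
\begin{proof}
The group $\gamma_c\bF/\gamma_{c+1}\bF$ is free abelian, so it has a character $\chi$ with $\chi(w)=\lambda$. It is central in $\bF/\gamma_{c+1}\bF$, so extending $\chi$ by zero gives a tracial state on $C^*(\bF/\gamma_{c+1}\bF)$. Thus the tracial states extending $\chi$ form a non-empty closed face of the trace simplex. The GNS representation $\pi$ of an extreme point of this face is equal to $\chi$ on $\gamma_c\bF$, and it generates a finite factor with separable predual. This factor is injective because nilpotent groups are amenable. By Connes' theorem \cite{Co} it is a matrix algebra or the hyperfinite II$_1$ factor, and both embed unitally in $\cP$.
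\end{proof}

Let $\sigma_1,\sigma_2,\sigma_3\in M_2$ be the Pauli matrices, so that $\sigma_3=\diag(1,-1)$ and $\sigma_1\sigma_2=\ii\sigma_3$. The core of the proof is the following local statement.

\begin{prop}\label{prop_local}
There exist $k\in\bbN$ and $0<\delta\le1$, depending only on $w$, with the following property. Let $\cP$ be a $\mathrm{II}_1$ factor, $\lambda\in S^1$ and $0<\eps\le\delta$. For $x\in X$, let $Z_x\in M_2\otimes M_k\otimes\cP=M_{2k}(\cP)$ be a self-adjoint diagonal matrix of trace zero with $\norm{Z_x}\le\delta$. Then
\begin{equation}\label{eq_target}
\bigoplus_{x\in X}\lambda\exp\big(\ii\eps(\sigma_3+Z_x)\big)
\end{equation}
is a value of $w$ on the unitary group of $B(\ell^2X)\otimes M_2\otimes M_k\otimes\cP$.
\end{prop}

We first set up the spaces in which the equation will be solved. By Fack--de la Harpe \cite{FH}, an element $y$ of trace zero in a II$_1$ factor is a sum of a universally bounded number of commutators $[y',y'']$, with $\norm{y'}\norm{y''}$ bounded by a universal multiple of $\norm y$. Writing each $y'$ and $y''$ as a combination of four unitaries, we get a universal integer $\nu$ such that
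\begin{equation}\label{eq_FH}
y=\sum_{j=1}^{\nu}\mu_j[v_j,v_j']\quad\text{with unitaries }v_j,v_j'\text{ and scalars }\abs{\mu_j}\le\nu\norm y.
\end{equation}
Fix $k$ so large that
$$m\coloneqq d+2(k+\nu)\abs X\le(k-1)(k-2)/2.$$
Using \eqref{eq_paving}, fix $0<s_0\le1/2$ such that
\begin{equation}\label{eq_s0}
\sum_{q}\norm{(b_j)_q}_\infty\,e^{4s_0\abs q}\le1/2\qquad(1\le j\le5).
\end{equation}

Now let $\cP$ and $\lambda$ be given, and take $\pi$ from Lemma \ref{lem_scalar}. Let $u_1,\dots,u_m\in\U(\cP)$ be any list with $u_j=\pi(\bx_j)$ for $j\le d$. Its other members will be specified later. \emph{From here on, $C$ denotes constants which depend only on $w$ and on the choices of $X,S_j,K_j,\phi_j,k,s_0$ made for $w$.} In particular, they do not depend on $\cP$, $\pi$ or the $u_j$.

Let $\Lambda\subseteq\U(\cP)$ be the group generated by the $u_j$, with word length $\abs\cdot$, and put $\cN\coloneqq M_k\otimes\cP$. For $s\ge0$, and $y$ in $\cN$ or in $M_2\otimes\cN$, define
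$$\norm y_s\coloneqq\inf\Big\{\sum_{v\in\Lambda}\norm{c_v}e^{s\abs v}\ \Big|\ y=\sum_{v\in\Lambda}c_v\otimes v\Big\}\in[0,\infty],$$
where $(c_v)$ ranges over absolutely summable families of scalar matrices. This quantity increases with $s$ and dominates the operator norm. The space $\cN_s\coloneqq\{y\in\cN\mid\norm y_s<\infty\}$ is a quotient of a weighted $\ell^1$-algebra, and hence a Banach $*$-algebra. The same holds for $M_2\otimes\cN_s$. Every $y\in M_2\otimes\cN$ can be written uniquely as
$$y=y_0+\sigma_1y_1+\sigma_2y_2+\sigma_3y_3,\qquad y_j\in\cN,$$
and $\norm{y_j}_s\le\norm y_s$. We call $y$ \textbf{pure} if its component $y_0$ vanishes.

We store all the $u_j$ in two self-adjoint matrices, by a device familiar from the generator problem, cf.\ \cite{Wo}. Let $H_1\coloneqq\diag(1,2,\dots,k)\in\cN$. Let $H_2\in\cN$ be the self-adjoint matrix with entries $1$ in the positions $(i,i+1)$, with $u_1,\dots,u_m$ in $m$ fixed positions $(i,j)$ with $j\ge i+2$, and with zeros elsewhere on and above the diagonal. The \textbf{commutator norm} of $y\in\cN$ is
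$$\cn y_s\coloneqq\inf\big\{\norm{y'}_s+\norm{y''}_s\ \big|\ y=[H_1,y']+[H_2,y'']\big\}\in[0,\infty].$$
For $y\in M_2\otimes\cN$ we put $\cn y_s\coloneqq\cn{y_0}_s+\sum_{j=1}^3\norm{y_j}_s$. The commutator norm is $*$-invariant, and the elements on which it is finite form a Banach space. Also, $\norm y_s\le C\cn y_s$ for $s\le1$.

Finally, let $\cD_s\coloneqq(M_2\otimes\cN_s)^X$, viewed as an algebra of block diagonal matrices in $B(\ell^2X)\otimes M_2\otimes\cN$. Both norms are extended to functions on $X$, and to pairs of such functions, by taking the maximum.

The next lemma is the reason for these definitions. It is essential that the weight has to be increased for only one of the two factors.

\begin{lem}\label{lem_comm}
Let $0\le s<s'\le1$, $y\in\cD_{s'}$ and $z\in\cD_s$. Then
$$\cn{[y,z]}_s\le\frac C{s'-s}\norm y_{s'}\norm z_s.$$
Consequently, if $\Gamma$ is an iterated commutator of $z_1,\dots,z_n$, $n\ge2$, in which each $z_i$ occurs once, then for every $j$
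\begin{equation}\label{eq_multi}
\cn\Gamma_s\le\frac{C2^n}{s'-s}\norm{z_j}_s\prod_{i\ne j}\norm{z_i}_{s'}.
\end{equation}
\end{lem}
\begin{proof}
The component $[y,z]_0$ equals $\sum_{j=0}^3[y_j,z_j]$, so it suffices to consider $y\in\cN_{s'}$ and $z\in\cN_s$. Let $\kappa(y)\in[0,\infty]$ be the best constant such that $\cn{[y,z]}_s\le\kappa(y)\norm z_s$ for all $z\in\cN_s$. Then $\kappa(H_1),\kappa(H_2)\le1$. The identity $[yy',z]=[y,y'z]+[y',zy]$ gives
$$\kappa(yy')\le\kappa(y)\norm{y'}_s+\norm y_s\,\kappa(y').$$
The matrix units $e_{ii}$ are polynomials in $H_1$. Moreover, $e_{i,i\pm1}=e_{ii}H_2e_{i\pm1,i\pm1}$ and $1\otimes(H_2)_{ij}=\sum_le_{li}H_2e_{jl}$. So all matrix units and all $1\otimes u_j^{\pm1}$ are fixed polynomials in $H_1$ and $H_2$, and $\kappa$ is at most $C$ on them. For $c\in M_k$ and $v\in\Lambda$ it follows that
$$\kappa(c\otimes v)\le C\norm c(1+\abs v)e^{s\abs v}\le\frac C{s'-s}\norm c\,e^{s'\abs v}.$$
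Summing over $v$ proves the first claim. For the second, write $\Gamma=\pm[\Gamma',\Gamma'']$ with $z_j$ occurring in $\Gamma''$, and estimate $\norm{\Gamma'}_{s'}$ and $\norm{\Gamma''}_s$ by submultiplicativity.
\end{proof}

Since $\pi(\gamma_c\bF)\subseteq S^1$, conjugation by $\pi$ defines an action $\beta$ of $Q$ on $M_2\otimes\cN$, and $\norm{\beta_q(y)}_s\le e^{2s\abs q}\norm y_s$. We let $\cA_X$ act on $\cN_s^X$ and on $\cD_s$ by
$$(by)(x)\coloneqq\sum_qb_q(x)\,\beta_q\big(y(q^{-1}x)\big).$$
This extends the action on $\bbR^X$. It commutes with the adjoint, and with left and right multiplication by constant scalar matrices such as $\sigma_j$ and $H_1$. By \eqref{eq_s0}, each $b_j$ acts with norm at most $1/2$ when $s\le2s_0$. So the operators $G_j$ from \eqref{eq_G} are defined and have norm at most $C$ for these $s$. Put
$$\zeta\coloneqq G_5(1_{S_3}H_1+1_{S_4}H_2),\qquad H\coloneqq f\zeta\in\cN_{2s_0}^X.$$
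Then $H$ is self-adjoint, and by \eqref{eq_G}
\begin{equation}\label{eq_H}
H=0\ \text{ on }S_1\cup S_2,\qquad H=H_1\ \text{ on }S_3,\qquad H=H_2\ \text{ on }S_4.
\end{equation}

\begin{lem}\label{lem_zero}
Let $0\le s\le s_0$ and let $E\in\cN_s^X$ satisfy $\cn E_s\le1$. Then
$$E=f\xi+\ii[H,Y]$$
for some $\xi,Y\in\cN_s^X$ with $\norm\xi_s,\norm Y_s\le C$.
\end{lem}
\begin{proof}
We first show that $\cn{fG_4E}_s\le C$. For $b\in\cA_X$ let $\bar b$ denote the action of $b$ with $\beta$ omitted. It has norm at most $\norm b_{\ell^1}$ with respect to both $\norm\cdot_s$ and $\cn\cdot_s$. As $vyv^*-y=[v,yv^*]$ for $v\in\Lambda$, Lemma \ref{lem_comm} with $s'=2s_0$ yields
$$\cn{(b-\bar b)y}_s\le C\norm y_s\quad\text{for }b=b_4\text{ and for }b=fK_4.$$
The element $y\coloneqq(1-b_4)^{-1}E$ satisfies $\norm y_s\le C$ and
$$y=(1-\bar b_4)^{-1}\big(E+(b_4-\bar b_4)y\big).$$
Hence $\cn y_s\le C$, and then $\cn{fG_4E}_s=\cn{fK_4y}_s\le C$.

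The function $E-fG_4E$ is supported in $S_4$. So it equals $[H_1,y']+[H_2,y'']$, where $\norm{y'}_s,\norm{y''}_s\le C$ and $y''$ is supported in $S_4$. The function $y'''\coloneqq y'-fG_3y'$ is supported in $S_3$, and $f$ commutes with $[H_1,\cdot\,]$. Using \eqref{eq_H}, we obtain
$$E=f\big(G_4E+[H_1,G_3y']\big)+[H,\,y''+y'''].$$
This is the claim, with $Y=-\ii(y''+y''')$.
\end{proof}

Consider the functions
$$T\coloneqq\phi_1\sigma_1+\phi_2\sigma_2,\qquad T^\perp\coloneqq-\phi_2\sigma_1+\phi_1\sigma_2.$$
Their values are symmetries of trace zero in $M_2$, and
\begin{equation}\label{eq_pauli}
[T,T^\perp]=2\ii\sigma_3,\qquad[T^\perp,\sigma_3]=2\ii T,\qquad[\sigma_3,T]=2\ii T^\perp.
\end{equation}
For $z=(\xi,\eta)\in\cD_s^2$ define
$$\Phi_0(z)\coloneqq f\xi-e^{\ii\eta}Te^{-\ii\eta},\qquad L(z)\coloneqq f\xi-\ii[\eta,T].$$
The word equation will turn out to be a small perturbation of the equation $\Phi_0(z)=0$. The linear part $L$ of $\Phi_0$ reaches all pure elements.

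\begin{lem}\label{lem_pure}
Let $0\le s\le2s_0$.
\begin{enumerate}
\item[(i)] For every pure $E\in\cD_s$ there is $z\in\cD_s^2$ with $L(z)=E$ and $\norm z_s\le C\norm E_s$.
\item[(ii)] For every $Y\in\cN_s^X$ there are $\xi\in\cD_s$ and $Y'\in\cN_s^X$, of norm at most $C\norm Y_s$, such that $Y'$ is supported in $S_1\cup S_2$ and $L(\xi,\sigma_3(Y+Y'))=0$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $E=\sum_{j=1}^3\sigma_jE_j$. By \eqref{eq_pauli}, we have $L(0,-\frac12T^\perp E_3)=\sigma_3E_3$, and $L(0,\sigma_3Y)=2T^\perp Y$ for all $Y\in\cN_s^X$. For $j=1,2$, the function $E'_j\coloneqq fG_jE_j-E_j$ is supported in $S_j$, where $\phi_j$ vanishes. Hence $Y'\coloneqq\frac12(\phi_2E'_1-\phi_1E'_2)$ satisfies $2T^\perp Y'=-\sigma_1E'_1-\sigma_2E'_2$, and therefore
$$L\big(\sigma_1G_1E_1+\sigma_2G_2E_2,\ \sigma_3Y'\big)=\sigma_1E_1+\sigma_2E_2.$$
This proves (i). For (ii), apply the last formula to $\sigma_1E_1+\sigma_2E_2=-2T^\perp Y$.
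\end{proof}

To reach the remaining component, we move a small distance $t$ along a suitable vector in the kernel of $L$. We write $D\Phi_0(z)$ for the derivative of $\Phi_0$ at $z$.

\begin{lem}\label{lem_approx}
For every $0<t\le1$ there is a self-adjoint pair $z^t\in\cD_{2s_0}^2$ with the following properties.
\begin{enumerate}
\item[(i)] $\norm{z^t}_{2s_0}\le C$ and $\cn{\Phi_0(z^t)}_{s_0}\le Ct^3$.
\item[(ii)] If $0\le s\le s_0$ and $E\in\cD_s$ satisfies $\cn E_s\le1$, then there is $y\in\cD_s^2$ with
$$\norm y_s\le C/t\quad\text{and}\quad\cn{D\Phi_0(z^t)y-E}_s\le Ct.$$
\end{enumerate}
\end{lem}
\begin{proof}
Since $\phi_1,\phi_2\in f\bbR^X$, we have $T=f\xi_0$ for a fixed self-adjoint function $\xi_0\colon X\to M_2$. Put $\xi_1\coloneqq\sigma_3\zeta$ and $\eta_1\coloneqq\frac12T^\perp H$. By \eqref{eq_pauli},
$$[\eta_1,T]=-\ii\sigma_3H,\qquad L(\xi_1,\eta_1)=0,\qquad[\eta_1,[\eta_1,T]]=TH^2.$$
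The element $TH^2$ is pure. So Lemma \ref{lem_pure}(i), with $s=2s_0$, gives a pair $(\xi_2,\eta_2)$ of norm at most $C$ with $L(\xi_2,\eta_2)=-\frac12TH^2$. As $L$ commutes with the adjoint, we may take this pair to be self-adjoint. Define
$$z^t\coloneqq(\xi_0+t\xi_1+t^2\xi_2,\ t\eta_1+t^2\eta_2).$$
We have the expansion
\begin{equation}\label{eq_exp}
\Phi_0(z)=L(z)-T+\tfrac12[\eta,[\eta,T]]-\sum_{n\ge3}\frac{\ii^n}{n!}\ad_\eta^n(T).
\end{equation}
At $z=z^t$ the terms of order $1$, $t$ and $t^2$ cancel, and all other terms are iterated commutators. Thus (i) follows from \eqref{eq_multi} with $s'=2s_0$.

Differentiating \eqref{eq_exp} and using \eqref{eq_multi} in the same way, we get for $s\le s_0$ and $y=(\xi,\eta)\in\cD_s^2$
\begin{equation}\label{eq_der}
\cn{D\Phi_0(z^t)y-L(y)-tB(y)}_s\le Ct^2\norm y_s,\qquad\cn{B(y)}_s\le C\norm y_s,
\end{equation}
where
$$B(y)\coloneqq\tfrac12[\eta_1,[\eta,T]]+\tfrac12[\eta,[\eta_1,T]]=\ii[\sigma_3H,\eta]+\tfrac12[[\eta_1,\eta],T].$$
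The last summand is pure, because $T$ takes values in $M_2$.

Now let $\cn E_s\le1$. Using Lemma \ref{lem_zero}, write the component $E_0$ as $f\xi'+\ii[H,Y]$. Lemma \ref{lem_pure}(ii) provides a pair $y'=(\xi'',\sigma_3(Y+Y'))$ with $L(y')=0$ and $\norm{y'}_s\le C$. By \eqref{eq_H} we have $[H,Y']=0$, so that $B(y')_0=\ii[H,Y]$. Thus $E-f\xi'-B(y')$ is pure. By Lemma \ref{lem_pure}(i) it equals $L(y'')$ for some $y''$ with $\norm{y''}_s\le C$. The pair
$$y\coloneqq t^{-1}y'+(\xi',0)+y''$$
has norm at most $C/t$ and satisfies $L(y)+tB(y)=E+tB(y'')$. Together with \eqref{eq_der}, this proves (ii).
\end{proof}

So we have an approximate solution with error of order $t^3$, at which the derivative can be inverted at a cost of order $1/t$. This is enough for Newton's method.

\begin{proof}[Proof of Proposition \ref{prop_local}]
Let $0<t\le1$ and $\delta\coloneqq t^3$. We will require $t$ to be small finitely many times, each time in terms of the constants $C$ only. Hence the final value of $\delta$ depends only on $w$. Let $\cP$, $\lambda$, $\eps$ and $Z_x$ be as in the statement.

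\emph{Step 1: the choice of the unitaries.} Let $Z_{x,1},\dots,Z_{x,2k}\in\cP$ be the diagonal entries of $Z_x$. Each of them has the form $\frac\delta2(u+u^*)$ with $u$ unitary. Their sum has trace zero and norm at most $2k\delta$, so it has a decomposition \eqref{eq_FH}. Altogether this involves $2(k+\nu)\abs X$ unitaries, and we take these as $u_{d+1},\dots,u_m$. In terms of the matrix units of $M_{2k}$,
$$Z_x=e_{11}\otimes\sum_jZ_{x,j}+\sum_j[e_{j1}\otimes Z_{x,j},\,e_{1j}\otimes1].$$
Thus $Z_x$ is a sum of $\nu+2k$ commutators $[y',y'']$ with $\norm{y'}_{2s_0}\norm{y''}_{2s_0}\le C\delta$. For each $x$, conjugate by a unitary in $M_2$ which carries $\sigma_3$ to $T(x)$. This preserves $\norm\cdot_{2s_0}$. So \eqref{eq_target} is conjugate to $\lambda\exp(\ii\eps(T+Z))$, where $Z$ is self-adjoint and, by Lemma \ref{lem_comm},
\begin{equation}\label{eq_Z}
\norm Z_{2s_0}\le C\delta,\qquad\cn Z_{s_0}\le C\delta.
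\end{equation}

\emph{Step 2: the equation.} Let $\rho$ be the representation of $\bF$ in $B(\ell^2X)\otimes M_2\otimes M_k\otimes\cP$ given by left translation in the first tensor factor and by $\pi$ in the last. Then $\rho(w)=\lambda$, and conjugation by $\rho$ implements our action of $Q$ on $\cD_s$. For a unitary $u\in\cD_0$, moving all factors $\rho(\bx_j)^{\pm1}$ to the right gives
\begin{equation}\label{eq_word}
w\big(u\rho(\bx_1),\rho(\bx_2),\dots,\rho(\bx_d)\big)=\lambda\,(q_1u)^{n_1}\cdots(q_lu)^{n_l}.
\end{equation}
Here the signs $n_j=\pm1$ and the elements $q_j\in Q$ correspond to the occurrences of $\bx_1^{\pm1}$ in $w$, and $\sum_jn_jq_j=f$ by the definition of the Fox derivative.

By the Baker--Campbell--Hausdorff formula in Dynkin's form, small elements of a Banach algebra satisfy
$$e^{y_1}\cdots e^{y_l}=\exp\Big(\sum_jy_j+\sum_{n\ge2}P_n(y_1,\dots,y_l)\Big).$$
Each $P_n$ is a real linear combination of iterated commutators of length $n$, and the absolute values of its coefficients sum to at most $C^n$. For $z=(\xi,\eta)$ put
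$$\Phi(z)\coloneqq f\xi+\sum_{n\ge2}(\ii\eps)^{n-1}P_n(n_1q_1\xi,\dots,n_lq_l\xi)-e^{\ii\eta}(T+Z)e^{-\ii\eta}.$$
By Lemma \ref{lem_approx}(i) there is a constant $R$, depending only on $w$, with $\norm{z^t}_{2s_0}\le R-1$. If $t$ is small, then for every $s\le2s_0$ the series defining $\Phi$ converges on the ball $\norm z_s\le R$, and $\Phi(z^*)=\Phi(z)^*$. Suppose that $z$ is self-adjoint, $\norm z_0\le R$ and $\Phi(z)=0$. Then for $u=e^{\ii\eps\xi}$, the word value \eqref{eq_word} equals
$$e^{\ii\eta}\,\lambda\exp\big(\ii\eps(T+Z)\big)\,e^{-\ii\eta}.$$
Since the set of word values is invariant under conjugation, it remains to find such a zero of $\Phi$.

\emph{Step 3: estimates.} For $n\ge2$, the homogeneous part of $\Phi$ of degree $n$ is the restriction to the diagonal of an $n$-linear combination of iterated commutators. This $n$-linear map satisfies \eqref{eq_multi} for $s'\le2s_0$, with $C2^n$ replaced by $c_n\coloneqq C^n(\eps^{n-1}+1/n!)$. For small $t$ we have $\sum_nn^2R^nc_n\le C$. We telescope each homogeneous part, and obtain the following for $0\le s<s'\le2s_0$, for $\norm z_{s'},\norm{z+y}_{s'}\le R$, and for $y'\in\cD_s^2$:
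\begin{align}
\cn{D\Phi(z+y)y'-D\Phi(z)y'}_s&\le\frac C{s'-s}\norm y_{s'}\norm{y'}_s,\label{eq_lip}\\
\cn{\Phi(z+y)-\Phi(z)-D\Phi(z)y}_s&\le\frac C{s'-s}\norm y_{s'}^2.\label{eq_quad}
\end{align}
Apart from the constant term $-Z$, every term of $\Phi-\Phi_0$ is an iterated commutator containing a factor $\eps$ or $Z$. Hence \eqref{eq_multi} and \eqref{eq_Z} give, for $s\le s_0$,
$$\cn{(\Phi-\Phi_0)(z^t)}_{s_0}\le Ct^3,\qquad\cn{D(\Phi-\Phi_0)(z^t)y}_s\le Ct^3\norm y_s.$$
So Lemma \ref{lem_approx} also holds for $\Phi$ in place of $\Phi_0$. For small $t$, we thus have numbers $\alpha=Ct^3$ and $K=C/t$ with two properties. First, $\cn{\Phi(z^t)}_{s_0}\le\alpha$. Second, for all $s\le s_0$ and all $E$ with $\cn E_s<\infty$, there is $y\in\cD_s^2$ with
\begin{equation}\label{eq_inv}
\norm y_s\le K\cn E_s,\qquad\cn{D\Phi(z^t)y-E}_s\le\tfrac14\cn E_s.
\end{equation}
Note that $K\alpha$ and $K^2\alpha$ tend to zero with $t$.

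\emph{Step 4: the iteration.} Put $s_n\coloneqq2^{-n}s_0$ and $z_0\coloneqq z^t$. We construct self-adjoint pairs $y_n$ and $z_{n+1}=z_n+y_n$ such that
\begin{equation}\label{eq_ind}
\cn{\Phi(z_n)}_{s_n}\le4^{-n}\alpha,\qquad\norm{y_n}_{s_n}\le2K4^{-n}\alpha.
\end{equation}
For small $t$ we have $3K\alpha\le1$, so these bounds imply $\norm{z_{n+1}}_{s_n}\le R$.

Suppose that $y_j$ has been constructed for $j<n$, and that the first inequality in \eqref{eq_ind} holds for $n$. For $j<n$ we have $s_j-s_n\ge2^{-j-1}s_0$. So \eqref{eq_lip} gives, for small $t$ and all $y\in\cD_{s_n}^2$,
$$\cn{D\Phi(z_n)y-D\Phi(z_0)y}_{s_n}\le\sum_{j<n}C2^jK4^{-j}\alpha\,\norm y_{s_n}\le\frac1{4K}\norm y_{s_n}.$$
Therefore \eqref{eq_inv} holds for $D\Phi(z_n)$ and $s=s_n$, with $\frac12$ in place of $\frac14$. Apply it to $E=-\Phi(z_n)$, then to the resulting error, and so on. Summing the corrections, we find $y_n$ with
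$$D\Phi(z_n)y_n=-\Phi(z_n),\qquad\norm{y_n}_{s_n}\le2K4^{-n}\alpha.$$
As $D\Phi(z_n)$ commutes with the adjoint, we may replace $y_n$ by its self-adjoint part. By \eqref{eq_quad}, for small $t$,
$$\cn{\Phi(z_{n+1})}_{s_{n+1}}\le C2^n(K4^{-n}\alpha)^2\le4^{-n-1}\alpha.$$
Both smallness conditions have the form $CK^2\alpha\le1$, and do not depend on $n$. This completes the induction. The sequence $(z_n)$ converges in $\cD_0^2$, and its limit is the required zero of $\Phi$.
\end{proof}

It remains to locate a piece of the form \eqref{eq_target} inside a given unitary.

\begin{proof}[Proof of Theorem \ref{thm_II1}]
We claim that for every II$_1$ factor $\cM$ and every $g\in\U(\cM)$, there is a non-zero projection $p$ commuting with $g$ such that $gp\in w(\U(p\cM p))$. Granting this, take a maximal orthogonal family of such projections. Its sum is $1$, since otherwise the claim would apply to the complementary corner. The theorem then follows from Lemma \ref{lem_red}(ii).

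If $g$ has an eigenvalue, let $p$ be the corresponding spectral projection and use Lemma \ref{lem_scalar}. Otherwise, the spectral measure $\mu$ of $g$ with respect to the trace has no atoms. Let $k$ and $\delta$ be as in Proposition \ref{prop_local}. The support of $\mu$ is infinite, so it contains two points $\lambda_0e^{\ii\eps}$ and $\lambda_0e^{-\ii\eps}$ with $0<\eps\le\delta$. The two arcs
$$I_\pm\coloneqq\big\{\lambda_0\exp\big(\ii\eps(\pm1+\theta)\big)\ \big|\ \abs\theta\le\delta/2\big\}$$
are disjoint and have positive measure. We regard $\theta$ as a function on their union. Choose Borel sets $A_\pm\subseteq I_\pm$ of equal positive measure, and let $\bar\theta$ be the mean of $\theta$ over $A_+\cup A_-$. Put $\lambda\coloneqq\lambda_0e^{\ii\eps\bar\theta}$ and $\theta'\coloneqq\theta-\bar\theta$, so that $\abs{\theta'}\le\delta$.

By Lyapunov's convexity theorem, the atomless vector measure $A\mapsto(\mu(A),\int_A\theta'\,d\mu)$ has convex range on the subsets of any given Borel subset of $A_+\cup A_-$. Hence $A_+$ can be partitioned into sets $A_{+,x}$, $x\in X$, which all have the same measure and the same integral of $\theta'$. We partition $A_-$ likewise. Then $\theta'$ has integral zero over each set $A_{+,x}\cup A_{-,x}$. Split every $A_{\pm,x}$ further into $k$ sets of equal measure.

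The resulting $2k\abs X$ spectral projections of $g$ have the same trace, so they are equivalent. Let $p$ be their sum, and complete them to a system of matrix units. This gives an isomorphism
$$p\cM p\cong B(\ell^2X)\otimes M_2\otimes M_k\otimes\cP$$
with a II$_1$ factor $\cP$, under which $gp$ takes the form \eqref{eq_target}. The matrices $Z_x$ are given by $\theta'$, so they are self-adjoint and diagonal, of trace zero and of norm at most $\delta$. Proposition \ref{prop_local} proves the claim.
\end{proof}

\begin{rem}
Lemma \ref{lem_scalar}, Lyapunov's theorem and the exhaustion argument all rely on the absence of minimal projections. The proof does not give exact surjectivity on any $\SU(n)$.
\end{rem}

\section{Word maps for general von Neumann algebras}\label{sec_general}

We pass from factors to arbitrary algebras by direct integral theory, for which we refer to \cite[Section IV.8 and the Appendix]{Ta}.

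\begin{proof}[Proof of Theorem \ref{thm_general}]
If $\cM$ has a non-zero summand of finite type I, then it has a summand $M_n(\mathcal Z)$ with $\mathcal Z\neq0$ abelian. There, every group commutator has determinant one. So the commutator word is not surjective on $\U(\cM)$.

Conversely, suppose that there is no such summand. Let $w\ne1$ and $g\in\U(\cM)$. Halving the identity repeatedly, we find a unital copy of the UHF algebra $M_{2^\infty}$ in $\cM$. We may replace $\cM$ by the von Neumann algebra generated by this copy and $g$. Then the GNS space of every normal state is separable, so $\cM$ is a direct sum of algebras with separable predual. By Lemma \ref{lem_red}(ii), we may assume that $\cM$ itself has separable predual.

Write $\cM=\int_\Omega^\oplus\cM_\omega\,d\mu(\omega)$ as a direct integral of factors over a standard probability space, and write $g=\int_\Omega^\oplus g_\omega\,d\mu(\omega)$. Almost every $\cM_\omega$ contains $M_{2^\infty}$ and is therefore infinite-dimensional. After discarding a null set, we may assume that all $\cM_\omega$ are infinite-dimensional factors on $\ell^2\bbN$, that $\omega\mapsto g_\omega$ is a Borel field of unitaries, and that the commutants $\cM_\omega'$ are generated by a sequence of Borel fields. Then
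$$\big\{(\omega,a_1,\dots,a_d)\in\Omega\times\U(\ell^2\bbN)^d\ \big|\ a_j\in\cM_\omega\text{ for all }j,\ w(a_1,\dots,a_d)=g_\omega\big\}$$
is a Borel set. It projects onto $\Omega$ by Theorem \ref{thm_II1} and Proposition \ref{prop_inf}. By the Jankov--von Neumann selection theorem it has a $\mu$-measurable section. This section defines $a_1,\dots,a_d\in\U(\cM)$ with $w(a_1,\dots,a_d)=g$.
\end{proof}

\end{document}
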